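# Deciding isomorphism with invertible maps

Claude

*Autonomous unpublished manuscript*

**Abstract**

Dawar and Holm showed that their invertible-map game gives polynomial-time isomorphism tests which separate the Cai-Fürer-Immerman graphs, and so go beyond the Weisfeiler-Leman method. We prove that a fixed level of the game separates *all* non-isomorphic structures of bounded colour class size: $O(d^3)$ pebbles suffice for classes of size $d$, whatever groups act on them. The same argument shows that fixed-point logic with rank captures polynomial time on these structures. We deduce that $O((n\log n)^{6/7})$ pebbles decide isomorphism of all graphs with at most $n$ vertices, whereas the Weisfeiler-Leman method needs dimension $\Omega(n)$. We also show that $\Omega(n^{1/6})$ pebbles are necessary, even when every prime is available. The previous lower bound was sub-logarithmic.

## 1 Introduction

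Descriptive complexity has long sought a logic that expresses exactly the polynomial-time (PTIME) properties of finite structures. The standard obstacle is the construction of Cai, Fürer and Immerman [6]. It gives non-isomorphic graphs on $n$ vertices that the Weisfeiler-Leman method separates only in dimension $\Omega(n)$, and it shows that fixed-point logic with counting falls short of PTIME. These graphs have colour classes of bounded size. Isomorphism of such structures is in PTIME [2, 13], but the algorithms work with generating sets of permutation groups, which a logic has no evident means of choosing. Bounded colour class size has therefore become a test case for stronger logics. In Choiceless Polynomial Time, for instance, canonisation was achieved for colour classes with abelian groups [1], and later for graphs whose colour classes have dihedral groups [19].

Another candidate is IFPR, the fixed-point logic with matrix-rank operators [9]. To study it, Dawar and Holm [10] introduced the *invertible-map game*, with parameters $k$ (the number of pebbles), $m$ (an arity) and $\Omega$ (a finite set of primes). They proved that the resulting equivalence $\approx^k_{m,\Omega}$ is decidable in polynomial time and refines equivalence in finite-variable rank logic. They also proved that these equivalences are strictly stronger than the Weisfeiler-Leman method, because a fixed level separates the Cai-Fürer-Immerman graphs.

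Later work has mostly concerned the limits of the game. Dawar, Grädel and Pakusa [8] showed that it fails to decide isomorphism if any one prime is withheld. Building on Lichter's separation of rank logic from PTIME [17], Dawar, Grädel and Lichter [7] showed that no fixed level succeeds even with all primes. Their lower bound on $k$ is sub-logarithmic in the size of the structures, and they asked whether it can be strengthened. We know of no general upper bound on $k$ beyond the linear one inherited from the Weisfeiler-Leman method.

In this paper we strengthen the separation of Dawar and Holm to a completeness theorem. With $O(d^3)$ pebbles and the primes up to $d$, the game decides isomorphism of all structures of a fixed arity whose colour classes have size at most $d$ (Theorem 3.1). No assumption is made about the groups acting on the classes. The proof also shows that IFPR captures PTIME on these structures (Theorem 3.5). For arbitrary graphs with at most $n$ vertices, we show that the number of pebbles needed lies between $\Omega(n^{1/6})$ and $O((n\log n)^{6/7})$ (Theorems 5.1 and 5.2). Thus the game beats the Weisfeiler-Leman method by a polynomial factor in the worst case over all graphs. The lower bound answers the question of [7], and excludes the possibility, raised in [8], that polylogarithmically many pebbles suffice.

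The upper bounds rest on a theorem about constraints that are cosets in a product of finite groups. Berkholz and Grohe [5] used such constraints to study linear relaxations of isomorphism. Lichter and Pago [18] showed that several affine relaxations fail on them, while Barto, Hadek and Zhuk [3] showed that relaxations over a prime field succeed for the dihedral group of order eight and for $\mathbb Z_{p^2}$. We prove that *every* finite group is handled by a relaxation in which each local solution must extend to a linear one. This requirement is a prime-field version of Ó Conghaile's cohomological consistency [20].

## 2 Preliminaries

All structures and groups are finite, and vocabularies are relational. The universes of $\mathbf A$ and $\mathbf B$ are $A$ and $B$. Logarithms are to base 2. We refer to [12] for finite model theory and to [15] for group theory.

### 2.1 Structures and games

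A structure is *$d$-bounded* if it has a distinguished relation $\preceq$ that is a total preorder whose equivalence classes, the *colour classes*, have at most $d$ elements.

Let $2m\le k$ and let $\Omega$ be a finite non-empty set of primes. The $(k,m,\Omega)$-*invertible-map game* [10] is played with $k$ pairs of pebbles on structures $\mathbf A$ and $\mathbf B$. For $P\subseteq A^m\times A^m$, let $\chi_P$ be its $0$-$1$ matrix. A round has three steps.

1. Spoiler names a prime $p\in\Omega$ and takes up $2m$ pairs of pebbles.
2. Duplicator gives partitions $\mathbf P$ of $A^m\times A^m$ and $\mathbf Q$ of $B^m\times B^m$, a bijection $f:\mathbf P\to\mathbf Q$, and an invertible $B^m\times A^m$ matrix $\Theta$ over $\mathbb F_p$ with $\Theta\chi_P=\chi_{f(P)}\Theta$ for all $P\in\mathbf P$.
3. Spoiler chooses $P\in\mathbf P$ and puts the pebbles on any tuple of $P$ and any tuple of $f(P)$.

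Duplicator loses if $|A|\ne|B|$, if she cannot move, or if the pebbles ever fail to define a partial isomorphism. A position $(\vec a,\vec b)$ is *winning* if she can play from it forever. We write $\mathbf A\approx^k_{m,\Omega}\mathbf B$ if the empty position is winning. Isomorphic structures are equivalent, and a winning position stays winning when pebbles are removed or renumbered.

### 2.2 Local functions and designs

Let $W=\prod_{i\in I}W_i$ be a finite product of finite sets. For $S\subseteq I$, the projections of $x\in W$ and $Y\subseteq W$ are written $x_S$ and $Y_S$. We write $i$ for the subscript $\{i\}$. A function $W\to\mathbb F_p$ is *$s$-local* if it depends on at most $s$ coordinates, and $\mathcal F_s(W)$ is the span of the $s$-local functions.

An $\mathbb F_p$-*weighting* of a finite set $Z$ is a function $\nu:Z\to\mathbb F_p$ whose values sum to 1. We put $\nu[f]=\sum_z\nu(z)f(z)$. Images and marginals of weightings are defined as for probability distributions.

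A *design of degree $K$* is a family of weightings $\mu_T$ of $W_T$, for $|T|\le K$, such that $\mu_S$ is the marginal of $\mu_T$ whenever $S\subseteq T$. A design gives a linear functional on $\mathcal F_K(W)$ with $\mu[f]=\mu_T[f]$ whenever $f$ depends only on $T$. To define it, choose for each $W_i$ a basis of functions containing the constant 1, and prescribe $\mu$ on the products with at most $K$ non-constant factors.

### 2.3 Cosets

A *coset* is a left coset $C=xG$ of a subgroup $G$, which is determined by $G=C^{-1}C$. For a non-empty subset $Z$ of a group, $\overline Z$ denotes the least coset containing $Z$. It consists of the alternating products $z_1z_2^{-1}z_3\cdots z_{2s+1}$ of elements of $Z$. In particular, this closure commutes with projections.

A subgroup $H$ of a direct product is *$r$-closed* if it contains every $h$ such that $h_S\in H_S$ for all $|S|\le r$. Any subgroup defined by conditions on at most $r$ coordinates at a time is $r$-closed.

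## 3 Playing on bounded colour classes

Throughout Sections 3 and 4, let $r\ge3$ and $d\ge2$. Our main result is the following.

**Theorem 3.1.** *Let $\mathbf A$ and $\mathbf B$ be $d$-bounded structures whose relations have arity at most $r$. Suppose that $m\ge3rd^3$, that $k\ge3m$, and that $\Omega$ contains all primes up to $d$. Then $\mathbf A\approx^k_{m,\Omega}\mathbf B$ if and only if $\mathbf A\cong\mathbf B$.*

None of these primes can be omitted: the structures of [8] that defeat the game without the prime $p$ have colour classes of size $p$.

### 3.1 Stable families

We first isolate what the proof needs from a winning strategy. A family of non-empty sets $X_S\subseteq\mathrm{Sym}(d)^S$, indexed by the sets $S\subseteq I$ with $|S|\le K$, is *$K$-stable* if it has the following property.

> For every $S$, every $x\in X_S$ and every prime $p\le d$, there is a design $\mu$ of degree $K$ over $\mathbb F_p$ such that each $\mu_T$ is supported on $X_T$ and $\mu_S$ is the point mass at $x$.

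We call $\mu$ a design *through $x$*. For $S\subseteq T$, designs through the elements of $X_T$ show that $X_T$ projects into $X_S$, and designs through the elements of $X_S$ show that it projects onto $X_S$.

**Theorem 3.2** (Coset theorem). *If $X$ is $3rd^2$-stable, then there is $g\in\mathrm{Sym}(d)^I$ with $g_S\in\overline{X_S}$ for all $|S|\le r$.*

The proof occupies Section 4. Here we derive its consequences.

### 3.2 From winning strategies to stable families

The next lemma reads a design off the columns of Duplicator's matrix. A related connection between the game and algebraic proof systems was established by Dawar and Vagnozzi [11].

**Lemma 3.3.** *Let $(\vec a,\vec b)$ be winning, with $|\vec a|+2m\le k$, and let $p\in\Omega$.*

1. *There is a bijection $h:A\to B$ such that $(\vec au,\vec b\,h(u))$ is winning for all $u\in A$.*
2. *There are $\mathbb F_p$-weightings $\mu_{\vec u}$ of $B^m$, for $\vec u\in A^m$, such that $(\vec a\vec u,\vec b\vec v)$ is winning whenever $\mu_{\vec u}(\vec v)\ne0$. For every map $\pi:[m]\to[m]$, the weighting $\mu_{\vec u\circ\pi}$ is the image of $\mu_{\vec u}$ under $\vec v\mapsto\vec v\circ\pi$.*

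*Proof.* Let Spoiler name $p$ and take $2m$ unused pairs of pebbles, and consider a winning reply. Every tuple of a block $P$, played against every tuple of $f(P)$, gives a winning position. All these tuples therefore satisfy the same equalities. Hence
$$\Theta\chi_{R^A}=\chi_{R^B}\Theta\tag{1}$$
for every $2m$-ary relation $R$ defined by equalities.

If $P$ contains a tuple $(\vec u,\vec u)$, then $\chi_P$ and $\chi_{f(P)}$ are diagonal. They have equal rank, so $|P|=|f(P)|$. Matching the blocks that consist of constant tuples gives the bijection $h$. Moreover, the equation $\Theta\chi_P=\chi_{f(P)}\Theta$ shows that $\Theta(\vec v,\vec u)\ne0$ implies $(\vec v,\vec v)\in f(P)$. In that case $(\vec a\vec u,\vec b\vec v)$ is winning.

Equation (1) for the full relation says that all row and column sums of $\Theta$ are equal. Their common value is non-zero because $\Theta$ is invertible, so we may scale it to 1. Let $\mu_{\vec u}$ be the column of $\Theta$ indexed by $\vec u$. The last assertion is (1) for the relation consisting of all pairs $(\vec u\circ\pi,\vec u)$. □

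Relative to a winning position $(\vec a,\vec b)$, call a partial map from $A$ to $B$ *good* if it has the form $\vec u\mapsto\vec v$, where $\vec u\in A^m$ and $(\vec a\vec u,\vec b\vec v)$ is winning.

**Lemma 3.4.** *Let $m\ge3rd^3$, let $\Omega$ contain all primes up to $d$, and let $(\vec a,\vec b)$ be winning with $|\vec a|+3m\le k$. Let $(A_i)_{i\in I}$ and $(B_i)_{i\in I}$ be families of disjoint subsets of $A$ and $B$ with $1\le|A_i|=|B_i|\le d$. Suppose that good maps send elements of $A_i$ into $B_i$.*

*Then there is a bijection $g:\bigcup A_i\to\bigcup B_i$ whose restriction to any non-empty union of at most $r$ of the $A_i$ is an alternating composition of good maps with that domain.*

*Proof.* By numbering $A_i$ and $B_i$, regard the bijections between them as elements of $\mathrm{Sym}(d)$. For $1\le|S|\le3rd^2$, let $X_S$ be the set of good maps with domain $\bigcup_{i\in S}A_i$. This domain has at most $m$ elements. Let $X_\emptyset$ consist of the empty map.

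Given $x\in X_S$, extend $(\vec a,\vec b)$ by $m$-tuples witnessing that $x$ is good (or by nothing, if $S=\emptyset$). Apply Lemma 3.3(2) to the extended position. For each non-empty $T$, choose $\vec u\in A^m$ listing $\bigcup_{i\in T}A_i$, possibly with repetitions, and read $\mu_{\vec u}$ as a weighting $\mu_T$ of $X_T$.

If $T'\subseteq T$, the tuple chosen for $T'$ has the form $\vec u\circ\pi$. So these weightings form a design. Winning positions are partial isomorphisms, so $\mu_S$ is supported on $x$ alone. The case $S=\emptyset$ shows that no $X_T$ is empty. Thus $X$ is $3rd^2$-stable, and Theorem 3.2 supplies $g$. □

*Proof of Theorem 3.1.* Suppose that $\mathbf A\approx^k_{m,\Omega}\mathbf B$. If a position $(u,v)$ is winning, Lemma 3.3(1) shows that $u$ and $v$ have equally many strict $\preceq$-predecessors and lie in colour classes of equal size. The same lemma, at the empty position, matches the elements of $A$ and $B$ in winning pairs.

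It follows that the $i$-th colour classes $A_i$ and $B_i$ have equal size, and that good maps send $A_i$ into $B_i$. Take $g$ from Lemma 3.4. On any $r$ classes it is a composition of isomorphisms between induced substructures. Hence it is an isomorphism. □

### 3.3 Capturing polynomial time

Stability can be tested by solving linear equations. This lets us canonise one piece of a structure at a time, following the scheme used for abelian colours in [1].

**Theorem 3.5.** *For every $d$ and every vocabulary, IFPR defines an ordered copy of each $d$-bounded structure. Consequently it captures PTIME on the $d$-bounded structures.*

*Proof.* Let $r\ge3$ bound the arities, and put $K=3rd^2$. By counting, IFPR defines the index and size of each colour class $A_i$. A *labelling* on a set $T$ of indices consists of bijections $A_i\to\{i\}\times[|A_i|]$ for $i\in T$.

A *sketch* assigns, to some of the sets $S$ of at most $r$ indices, a structure $\mathbf D_S$ on $\bigcup_{i\in S}\{i\}\times[|A_i|]$. It can be stored as a relation on numbers. A labelling on $T$ *respects* the sketch if it maps the substructure on $\bigcup_{i\in S}A_i$ isomorphically to $\mathbf D_S$ whenever $S\subseteq T$ and $\mathbf D_S$ is assigned. The sketch is *realisable* if some labelling of all classes respects it.

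A sketch is realisable if and only if there is a $K$-stable family of labellings that respect it. In one direction, take the restrictions of a global labelling. The other direction is Theorem 3.2, since the isomorphisms onto $\mathbf D_S$ form a coset.

To test for such a family, start with all respecting labellings on at most $K$ classes. Repeatedly delete every $x$ through which, for some prime $p\le d$, there is no design supported on the remaining labellings. No member of a stable family is ever deleted. If anything survives, the survivors form a stable family.

The existence of a design through $x$ is a linear system over $\mathbb F_p$. Its unknowns are the remaining labellings, each coded by a $Kd$-tuple that lists its classes in order, padded by repetition. The marginal equations are indexed by a labelling and one further class. The system is therefore definable, and its solvability is an equality between two ranks. The deleted labellings form an inflationary fixed point, so realisability is definable in IFPR.

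A second fixed point runs through the sets $S$ in lexicographic order. It assigns to each the least of the boundedly many candidates $\mathbf D_S$ that keeps the sketch realisable. The final sketch describes a copy of the input on an ordered universe. The Immerman-Vardi theorem, applied to this copy, completes the proof. □

## 4 Proof of the coset theorem

We construct a solution modulo smaller and smaller normal subgroups. Section 4.1 shows that, in low degree, a design agrees with an actual weighting of the solutions found so far. Section 4.2 uses such weightings to descend by one chief factor in every coordinate at once. Section 4.3 combines the two.

### 4.1 Realising designs

**Lemma 4.1.** *Let $Y$ be a coset of an $r$-closed subgroup $H\le\mathrm{Sym}(d)^I$, and let $\mu$ be a design of degree $2rd^2$ over $\mathbb F_p$. Suppose that each $x$ in the support of any $\mu_T$ satisfies $x_U\in Y_U$ for all $U\subseteq T$ with $|U|\le2r$. Then there is a weighting $\nu$ of $Y$ with $\nu_S=\mu_S$ for all $|S|\le r$.*

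We reduce this to $p$-groups and to groups of order prime to $p$. The reduction uses coordinatewise bijections, which need not be homomorphisms.

**Lemma 4.2.** *Let $H$ be a subgroup of a direct product, with projections $H_i$, and let $p$ be a prime. There are a $p$-subgroup $P\le H$, a group $Q\le\prod Q_i$ of order prime to $p$ with projections $Q_i$, and bijections $\beta_i:Q_i\times P_i\to H_i$, such that $\beta_i(1,a)=a$ for all $a\in P_i$ and $\prod\beta_i$ maps $Q\times P$ onto $H$.*

*Proof.* We use induction on $|H|$. If $H$ is $p$-solvable, take a Sylow $p$-subgroup $P$ and a Hall $p'$-subgroup $Q$. Then $H=QP$, so $H_i=Q_iP_i$, and $Q_i\cap P_i=1$. Let $\beta_i$ be multiplication.

Otherwise, let $M$ be minimal among the normal subgroups of $H$ that are not $p$-solvable, and let $R$ be the largest $p$-solvable normal subgroup of $M$. Every normal subgroup of $H$ properly contained in $M$ lies in $R$.

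The group $H$ acts by conjugation on the Sylow $p$-subgroups of $M/R$, and $M$ is transitive on them. Their number $q$ is prime to $p$. Also $q>1$, since $p$ divides $|M/R|$ and $M/R$ has no non-trivial normal $p$-subgroup. Let $H'$ be the stabiliser of one of them. It has a left transversal $(t_c)_{c\in\mathbb Z_q}$ in $H$ with all $t_c\in M$ and $t_0=1$. Induction gives $P$, $Q'$ and $\beta'_i$ for $H'$.

Let $L_i$ be the kernel of $H\to H_i$. There are two cases.

- If $M\le L_i$, then $(t_c)_i=1$ for all $c$, and $H'_i=H_i$. Put $Q_i=Q'_i$ and $\beta_i=\beta'_i$.
- Otherwise $[L_i,M]\le L_i\cap M\le R$, so $L_i\le H'$. The elements $(t_c)_i$ then form a transversal of $H'_i$ in $H_i$. Put $Q_i=\mathbb Z_q\times Q'_i$ and $\beta_i((c,b),a)=(t_c)_i\,\beta'_i(b,a)$.

Let $Q$ be the image of $\mathbb Z_q\times Q'$ in $\prod Q_i$. Then $\prod\beta_i$ maps $Q\times P$ onto $\bigcup_ct_cH'=H$. □

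**Lemma 4.3.** *Let $Q\le W=\prod Q_i$ have order prime to $p$. Every $f\in\mathcal F_r(W)$ vanishing on $Q$ is a sum of $2r$-local functions vanishing on $Q$.*

*Proof.* Let $\lambda\in\mathbb F_p[W]$ annihilate all $2r$-local functions that vanish on $Q$. By duality, it suffices to prove $\lambda[f]=0$. The assumption says that the marginal $\lambda_U$ lies in $\mathbb F_p[Q_U]$ for $|U|\le2r$.

By Maschke's theorem, $\mathbb F_p[Q]$ is a product of simple algebras $\varepsilon\mathbb F_p[Q]$, where $\varepsilon$ runs over the primitive central idempotents. Each maps to $\mathbb F_p[Q_U]$ either injectively or as zero.

If $\varepsilon$ survives in $\mathbb F_p[Q_S]$ for some $|S|\le r$, let $\nu_\varepsilon\in\varepsilon\mathbb F_p[Q]$ be the unique preimage of $\varepsilon\lambda_S$. Two choices $S,S'$ give the same element, namely the preimage of $\varepsilon\lambda_{S\cup S'}$. The sum $\nu$ of these elements is supported on $Q$, and $\nu_S=\lambda_S$ for all $|S|\le r$. Hence $\lambda[f]=\nu[f]=0$. □

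For $p$-groups we use Jennings' theorem [16]. The freedom to order the basis arbitrarily follows from Quillen's formulation [21] and the Poincaré-Birkhoff-Witt theorem for restricted Lie algebras.

**Proposition 4.4** (Jennings, Quillen). *Let $\Pi$ be a finite $p$-group, let $\Delta$ be the augmentation ideal of $\mathbb F_p[\Pi]$, and put $D_j=\{g:g-1\in\Delta^j\}$. Then $D_j/D_{j+1}$ is elementary abelian and central in $\Pi/D_{j+1}$.*

*Let $x_1,\dots,x_n$ be elements with weights $\omega_1,\dots,\omega_n$, listed in any order, such that those of weight $j$ lie in $D_j$ and give a basis of $D_j/D_{j+1}$. Then, for each $t\ge0$, the products $\prod_a(x_a-1)^{e_a}$ with $0\le e_a<p$ and $\sum e_a\omega_a\ge t$ form a basis of $\Delta^t$.*

**Lemma 4.5.** *Let $\Pi=\prod P_i$, where each $P_i\le\mathrm{Sym}(d)$ is a $p$-group, and let $P\le\Pi$ be $r$-closed. Every $f\in\mathcal F_r(\Pi)$ vanishing on $P$ is a sum of products $uv$, where $u$ is $r$-local and vanishes on $P$, and $v\in\mathcal F_{(r+1)d^2}(\Pi)$.*

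*Proof.* Let $\mathrm{Pol}_t$ be the space of functions on $\Pi$ whose linear extensions annihilate $\Delta^{t+1}$. For any list as in Proposition 4.4, and $0\le\xi_a<p$, we have
$$\prod_ax_a^{\xi_a}=\sum_{\vec e}\ \prod_a\binom{\xi_a}{e_a}\ \prod_a(x_a-1)^{e_a}.$$
These $|\Pi|$ group elements are thus distinct, so the $\xi_a$ are coordinates on $\Pi$. The formula also shows that $\mathrm{Pol}_t$ consists of the polynomials of weighted degree at most $t$ in these coordinates, where $\xi_a$ has weight $\omega_a$. In particular, $\mathrm{Pol}_s\cdot\mathrm{Pol}_t\subseteq\mathrm{Pol}_{s+t}$.

The ideal $\Delta$ is nilpotent, so $\Delta^d$ annihilates the permutation module $\mathbb F_p^d$ of each coordinate. Hence $D_d=1$, and the indicator of each event $g_i(y)=z$ lies in $\mathrm{Pol}_d$. Multiplying $rd$ such indicators gives the first inclusion below. Expanding $g=\prod_i(1+(g_i-1))$ in $\mathbb F_p[\Pi]$ gives the second:
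$$\mathcal F_r(\Pi)\subseteq\mathrm{Pol}_{rd^2},\qquad \mathrm{Pol}_t\subseteq\mathcal F_t(\Pi).\tag{2}$$

**Claim 1.** *Let $E'\trianglelefteq E\le\Pi$ with $E/E'$ elementary abelian. There are functions $\eta_a\in\mathrm{Pol}_d$ whose restrictions to $E$ form a basis of $\mathrm{Hom}(E/E',\mathbb F_p)$, such that every $f\in\mathrm{Pol}_t$ vanishing on $E'$ agrees on $E$ with some $\sum_a\eta_af_a$, where $f_a\in\mathrm{Pol}_t$.*

*Proof of claim.* Build a basis of each $D_j/D_{j+1}$ using first as many elements of $E'\cap D_j$ as possible, then elements of $E\cap D_j$, then others. List all elements of the first kind, say $x_1,\dots,x_{n'}$, then those of the second kind, $x_{n'+1},\dots,x_{n''}$, then the rest.

We have $|E'|=p^{n'}$ and $|E|=p^{n''}$. So $E'$ is defined by $\xi_a=0$ for $a>n'$, and $E$ by $\xi_a=0$ for $a>n''$. The elements of the second kind form a basis of $E/E'$, and their coordinates $\eta_a=\xi_a$ restrict to the dual basis. Write $f$ as a polynomial with exponents below $p$. If it vanishes on $E'$, each of its monomials contains some $\xi_a$ with $a>n'$. This gives the required expression on $E$. ◁

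Taking $E'$ to be a kernel, we see that every homomorphism from a subgroup of $\Pi$ to $\mathbb F_p$ extends to a function in $\mathrm{Pol}_d$.

For $|S|\le r$, put $P^S=\{g\in\Pi:g_S\in P_S\}$, and let $E_j=\bigcap_SP^SD_j$. Then $E_1=\Pi$, and $E_d=P$ because $P$ is $r$-closed. Let $J_t$ be the span of those functions in $\mathrm{Pol}_t$ that vanish on some $P^S$.

**Claim 2.** *For all $t$, every $f\in\mathrm{Pol}_t$ vanishing on $E_j$ lies in $J_{t+(j-1)d}$.*

*Proof of claim.* For $j=1$ we have $f=0$. Suppose that the claim holds for $j$, and let $f\in\mathrm{Pol}_t$ vanish on $E_{j+1}$.

By centrality, $P^SD_{j+1}$ is normal in $P^SD_j$, with elementary abelian quotient. The natural map from $E_j$ to the product of these quotients has kernel $E_{j+1}$. So Claim 1 applies to $E_{j+1}\trianglelefteq E_j$, giving $\eta_a$ and $f_a$. Moreover, on $E_j$ each $\eta_a$ is a sum over $S$ of homomorphisms $P^SD_j\to\mathbb F_p$ that vanish on $P^S$. Extend these to functions $\psi_{a,S}\in\mathrm{Pol}_d$.

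The function $\sum_{a,S}\psi_{a,S}f_a$ lies in $J_{t+d}$. Its difference from $f$ lies in $\mathrm{Pol}_{t+d}$ and vanishes on $E_j$, so it lies in $J_{t+jd}$ by induction. ◁

By (2) and Claim 2, the function $f$ of the lemma is a sum of functions $v\in\mathcal F_{(r+1)d^2}(\Pi)$, each vanishing on some $P^S$. Such a $v$ equals $uv$, where $u$ is the indicator of $g_S\notin P_S$. □

*Proof of Lemma 4.1.* After a translation we may assume $Y=H$. The design then lives on $W=\prod H_i$. It suffices to show that $\mu[f]=0$ for every $f\in\mathcal F_r(W)$ vanishing on $H$. Indeed, $\mu$ then defines a functional on the restrictions to $H$ of the functions in $\mathcal F_r(W)$, and any linear extension to all functions on $H$ is a suitable $\nu$.

Use Lemma 4.2 to identify $W$ with $\prod Q_i\times\prod P_i$, and $H$ with $Q\times P$. The group $P$ is $r$-closed: if $a_S\in P_S$ for all $|S|\le r$, then $a\in H$, and $a$ is identified with $(1,a)$, so $a\in P$.

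Now $f$ lies in $\mathcal F_r(\prod Q_i)\otimes\mathcal F_r(\prod P_i)$, and it is killed by the tensor product of the two restriction maps. It is therefore a sum of tensors $f'\otimes f''$ in this space for which $f'$ vanishes on $Q$ or $f''$ vanishes on $P$.

By Lemmas 4.3 and 4.5, $f$ is a sum of products, each having a $2r$-local factor that vanishes on $H$. Each product depends on at most
$$\max\{3r,\ 2r+(r+1)d^2\}\le2rd^2$$
coordinates. The assumption on supports shows that $\mu$ annihilates all of them. □

### 4.2 Lifting solutions

In this subsection the $G_i$ are arbitrary finite groups. A *consistent system* is a family of cosets $C_S\subseteq\prod_{i\in S}G_i$, for $|S|\le r$, such that $C_i=G_i$ and $C_T$ projects onto $C_S$ whenever $S\subseteq T$. Write $G_S=C_S^{-1}C_S$. These groups also project onto one another. A *solution* is an element $g\in\prod G_i$ with $g_S\in C_S$ for all $S$.

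Given normal subgroups $M_i\trianglelefteq G_i$, put $M=\prod M_i$ and
$$Y=\{g: g_S\in C_SM_S\text{ for all }|S|\le r\}.$$
This is the set of *solutions modulo $M$*. If it is non-empty, it is a coset of the $r$-closed group
$$H=\{h: h_S\in G_SM_S\text{ for all }|S|\le r\}.$$

**Lemma 4.6.** *Suppose that $Y\neq\emptyset$ and that each $M_i$ is trivial or an abelian minimal normal subgroup of $G_i$. For each non-trivial $M_i$, of exponent $p$ say, suppose there is a set $X_i$ with $\overline{X_i}=G_i$ and the following property. For every $x\in X_i$, there is an $\mathbb F_p$-weighting $\nu$ of $Y$ such that $\nu_i$ is the point mass at $x$ and $\nu_S$ is supported on $C_S$ for all $|S|\le r$. Then the system has a solution.*

*Proof.* Let $V_S=M_S/(M_S\cap G_S)$ and $V=\bigoplus_SV_S$, written additively. The group $H$ acts on $V$ by conjugation.

For $g\in Y$, choose $n\in M_S$ with $g_S\in C_Sn$, and let $c_S(g)$ be the class of $n$ in $V_S$. This is well defined, depends only on $g_S$, and is zero exactly when $g_S\in C_S$. For $h\in H$, define $b_S(h)$ in the same way from $h_S\in G_Sn$. Collecting the components, we have
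$$c(gh)=c(g)^h+b(h),\qquad b(hh')=b(h)^{h'}+b(h').$$
Thus $v\mapsto v^h+b(h)$ is an affine action of $H$ on $V$, and $c:Y\to V$ is equivariant. We must find a zero of $c$.

If $M_i\ne1$, the coset $Y_i$ contains $X_i$, so $H_i=G_i$ and $M_i$ is a simple $H$-module. Hence $V$ is semisimple. Let $V^1,\dots,V^\ell$ be its homogeneous components, where $V^s$ is a sum of copies of $M_{i_s}$. Write $c^s$ and $b^s$ for the corresponding components of $c$ and $b$.

Let $Z_s$ be the kernel of the linear action of $H$ on $M_{i_s}$, and number the components so that $|H:Z_s|$ is non-decreasing. The group $Z_s$ acts on $V^s$ by translations. So $b^s:Z_s\to V^s$ is an $H$-equivariant homomorphism, and its image $U^s$ is a submodule.

**Claim 3.** *$c^s(Y)\subseteq U^s$.*

*Proof of claim.* Put $i=i_s$. If $g,g'\in Y$ have $g_i=g'_i$, then $g^{-1}g'\in Z_s$. Therefore the class of $c^s(g)$ modulo $U^s$ depends only on $g_i$.

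Take $x\in X_i$ and its weighting $\nu$. Since every $\nu_S$ is supported on $C_S$, we have $\sum_g\nu(g)c^s(g)=0$ in the $\mathbb F_p$-space $V^s$. Since $\nu_i$ is the point mass at $x$, reducing this modulo $U^s$ shows that $c^s(g)\in U^s$ whenever $g_i=x$.

By equivariance, $\{g\in Y:c^s(g)\in U^s\}$ is a coset. Its $i$-th projection contains $X_i$, and hence is all of $G_i$. Membership in it depends only on $g_i$, so it equals $Y$. ◁

**Claim 4.** *Let $L$ be the kernel of the affine action of $H$ on $V^1\oplus\dots\oplus V^{s-1}$. Then $b^s(Z_s\cap L)=U^s$.*

*Proof of claim.* Every chief factor of $H/L$ is $H$-isomorphic, for some $t<s$, either to $M_{i_t}$ or to a chief factor of $H/Z_t$. The modules $M_{i_t}$ are not isomorphic to $M_{i_s}$.

An abelian chief factor $E/E'$ with $Z_t\le E'$ is centralised by $E$. Its centraliser therefore has index less than $|H:Z_t|\le|H:Z_s|$, so it is not isomorphic to $M_{i_s}$ either.

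Now $U^s/b^s(Z_s\cap L)$ is an equivariant quotient of $Z_sL/L$, and it is a sum of copies of $M_{i_s}$. It must therefore be zero. ◁

Suppose that $g\in Y$ has $c^t(g)=0$ for all $t<s$. By the two claims, some $h\in Z_s\cap L$ has $b^s(h)=-c^s(g)$. Then $c^t(gh)=0$ for all $t\le s$. After $\ell$ such steps we have a solution. □

Non-abelian factors need no linear algebra.

**Lemma 4.7.** *Suppose that $Y\ne\emptyset$ and that each $M_i$ is trivial or a non-abelian minimal normal subgroup of $G_i$. Then the system has a solution.*

*Proof.* Fix $g\in Y$ and put $Z_S=\{z\in M_S:g_Sz\in C_S\}$. We choose elements $n_i\in M_i$ one at a time. Call $z\in Z_S$ *admissible* if it agrees with the choices made so far. We maintain that every $Z_S$ has an admissible element, so that at the end $gn$ is a solution. Initially this holds because $g\in Y$.

Let $i$ be the next index; we may assume $M_i\ne1$. Say that $j\ne i$ *forces* a value if all admissible elements of $Z_{\{i,j\}}$ have that value at $i$. If $j$ and $j'$ both force values, an admissible element of $Z_{\{i,j,j'\}}$ shows that they are equal. Let $n_i$ be the forced value if there is one, and arbitrary otherwise.

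Let $S\ni i$. Before this choice, the admissible elements of $Z_S$ form a coset of $\bigcap_{j\in S}L_j$. Here $L_j\trianglelefteq G_S$ is defined by $\gamma_j=1$ if $n_j$ has been chosen, and by $\gamma_j\in M_j$ otherwise. The $i$-th projection of $L_j$ is normal in $G_i$, so it either contains $M_i$ or meets it trivially.

Suppose it meets $M_i$ trivially for some $j$. Then $j\ne i$, and $j$ forces a value because $G_S$ projects onto $G_{\{i,j\}}$. All admissible elements of $Z_S$ then have the value $n_i$.

Otherwise, consider the iterated commutator of all the $L_j$. It lies in their intersection, and its $i$-th projection contains $M_i$ because $[M_i,M_i]=M_i$. So every value in $M_i$ is taken by an admissible element. In both cases the condition is maintained. □

### 4.3 The induction

Stable families can be conditioned. Let $X$ be $K$-stable and $x\in X_U$. For $|S|\le K-|U|$, put
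$$X^x_S=\{z_S: z\in X_{S\cup U},\ z_U=x\}\subseteq X_S.$$
This family is $(K-|U|)$-stable. Indeed, let $\mu$ be a design through such a $z$. For each $T$, restrict $\mu_{T\cup U}$ to the tuples that extend $x$, and take the marginal on $T$. The total weight is $\mu_U(x)=1$, and the result is a design through $z_S$.

*Proof of Theorem 3.2.* For a stable family $X$, write $C_S=\overline{X_S}$ and $G_S=C_S^{-1}C_S$. We prove the following by induction on $j$.

> If $X$ is $(2rd^2+2rj)$-stable and each $N_i\trianglelefteq G_i$ has index at most $2^j$, then some $g$ satisfies $g_S\in C_SN_S$ for all $|S|\le r$.

Since $d!\le2^{d(d-1)/2}$, the theorem follows by taking $j=d(d-1)/2$ and all $N_i=1$.

The statement is invariant under left translation in each coordinate. We may thus assume $C_i=G_i$, so that the $C_S$ form a consistent system. For $j=0$, any $g\in\prod G_i$ will do.

Let $j>0$. Choose $M_i$ so that $M_i/N_i$ is a minimal normal subgroup of $G_i/N_i$, or put $M_i=G_i$ if $N_i=G_i$. Then $|G_i:M_i|\le2^{j-1}$. Let $Y$ be the set of solutions modulo $M$.

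Take $x\in X_U$ with $|U|\le2r$. The family $X^x$ has groups $G'_i\le G_i$, which are trivial for $i\in U$. Apply the induction hypothesis to $X^x$ and the normal subgroups $M_i\cap G'_i$. This gives $g\in Y$ with $g_U=x$. Hence $Y$ is non-empty, and
$$X_U\subseteq Y_U\qquad\text{for all }|U|\le2r.$$

Lemma 4.1 therefore applies to every design supported on $X$. For each $i$, each $x\in X_i$ and each prime $p\le d$, it gives an $\mathbb F_p$-weighting $\nu$ of $Y$ such that $\nu_i$ is the point mass at $x$ and $\nu_S$ is supported on $X_S\subseteq C_S$ for all $|S|\le r$. Every prime dividing $|G_i|$ is at most $d$.

Put $N'_i=M_i$ if $M_i/N_i$ is non-abelian, and $N'_i=N_i$ otherwise. Apply Lemma 4.6 in the groups $G_i/N'_i$, using the images of these weightings. It gives a solution modulo $N'$. Lemma 4.7, applied in the groups $G_i/N_i$, then gives a solution modulo $N$. □

## 5 Application to arbitrary graphs

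We now drop the restriction on colour classes and bound the number of pebbles in terms of the number of vertices.

### 5.1 A sublinear upper bound

**Theorem 5.1.** *Let $\mathbf G$ and $\mathbf H$ be graphs on $n\ge2$ vertices, and put $s=\lceil(n\log n)^{1/7}\rceil$. Suppose that $m\ge72s^6$, that $k\ge4m$, and that $\Omega$ contains all primes up to $2s^2$. Then $\mathbf G\approx^k_{m,\Omega}\mathbf H$ if and only if $\mathbf G\cong\mathbf H$.*

Spoiler first fixes a few vertices so that the graph splits into independent pieces with small colour classes. This step is a variant of Zemlyachenko's valence reduction [23].

*Proof.* Given a tuple $\vec a$ of vertices, the *type* of a vertex or pair is its type in three-variable counting logic $C^3$, with $\vec a$ as constants. The *fibre* $F(u)$ is the set of vertices with the same type as $u$. The *$v$-cell* of $u$ is the set of $w$ such that $(v,w)$ has the same type as $(v,u)$.

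Call $(v,u)$ *sparse* if its type is realised by at most half of $F(v)\times F(u)$. This relation is symmetric. By counting, it holds exactly when the $v$-cell of $u$ is at most half of $F(u)$. Let $N(v)$ be the set of $u$ for which $(v,u)$ is sparse.

Appending $v$ to $\vec a$ refines the fibres at least to the $v$-cells. It thus lowers $\sum_u\log|F(u)|$ by at least $|N(v)|$. This sum lies between $0$ and $n\log n\le s^7$. So there is a tuple $\vec a$ of length at most $s^6$ for which $|N(v)|<s$ for all $v$. Fix it, and call the connected components of the sparse relation *pieces*.

**Claim 5.** *Each piece meets each fibre in at most $2s^2$ vertices.*

*Proof of claim.* Let $|F(v)|>2s^2$, so that $v\in N(v)$. Take $u\in N(v)$ and $w\in N(u)$. The set $N(N(w))$ contains $v$ and has fewer than $s^2$ elements. It is definable from $w$ in $C^3$, so it contains the $w$-cell of $v$. Hence $(w,v)$ is sparse, and $w\in N(v)$. It follows that the piece of $v$ is $N(v)$, which has fewer than $s$ vertices. ◁

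Suppose that $\mathbf G\approx^k_{m,\Omega}\mathbf H$. Repeated use of Lemma 3.3(1) gives $\vec b$ such that $(\vec a,\vec b)$ is winning. Define types and pieces in $\mathbf H$ using $\vec b$.

The same lemma supplies Duplicator's moves in Hella's three-pebble bijection game [14] on $(\mathbf G,\vec a)$ and $(\mathbf H,\vec b)$. So winning extensions of $(\vec a,\vec b)$ preserve the types of pairs, and every type is realised equally often in the two graphs. In particular, the same types are sparse in both. The type of a pair determines whether it lies within a piece, since paths of any given length are definable with three variables.

Let $h$ be the bijection of Lemma 3.3(1) at $(\vec a,\vec b)$. Let $Z$ be the piece of a vertex $v$, and $Z'$ the piece of $h(v)$. Divide $Z$ and $Z'$ according to fibres. At the position $(\vec av,\vec b\,h(v))$, good maps send each part of $Z$ into the corresponding part of $Z'$. By Lemma 3.3(1), corresponding parts have equal size.

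Apply Lemma 3.4 with $r=3$ and $d=2s^2$. This is possible because $3rd^3=72s^6$ and $s^6+1+3m\le k$. We obtain a bijection $Z\to Z'$ that preserves the types of all pairs.

Call two pieces *alike* if there is such a bijection between them. Since $h$ is a bijection, the two graphs have equally many vertices, and hence equally many pieces, in each likeness class. We can thus assemble a bijection $\mathbf G\to\mathbf H$ that maps pieces to pieces and preserves types within them.

A pair that joins different pieces is not sparse, and between two given fibres there is at most one type that is not sparse. So the bijection preserves the types of all pairs, and it is an isomorphism. □

### 5.2 A polynomial lower bound

The next theorem shows that the dependence on $n$ in Theorem 5.1, and on $d$ in Theorem 3.1, must be at least polynomial.

**Theorem 5.2.** *For each $k\ge2$ there are non-isomorphic graphs $\mathbf G$ and $\mathbf H$ with $O(k^6)$ vertices such that $\mathbf G\approx^k_{m,\Omega}\mathbf H$ for all $m\le k/2$ and all $\Omega$. They have $16k^2$-bounded expansions with the same property.*

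Like Lichter [17], we use Cai-Fürer-Immerman graphs over $\mathbb Z_{2^i}$, and let Duplicator play orbit partitions and linear combinations of translations. As in [8], semisimplicity deals with the odd primes. The gain comes from taking the coefficients in characteristic 2 from the design of Beame and Riis [4] for the onto pigeonhole principle. We include a proof of the version we need.

**Lemma 5.3** (Beame and Riis). *Let $t$ be a power of 2. There are disjoint sets $L^+,L^-$ with $|L^+|-|L^-|=t$ and $|L^+|+|L^-|=t^2$, and an $\mathbb F_2$-weighting $\lambda$ of the partial matchings between them, with the following property. For every point $a$ and every set $y$ of fewer than $t-1$ pairs, the matchings that contain $y$ and miss $a$ have total weight 0.*

*Proof.* For $t=1$, take a single point. To pass from $t$ to $2t$, replace each $a\in L=L^+\cup L^-$ by three points $(a,i)$, $i\in\mathbb Z_3$, on the same side and one point $(a,*)$ on the other side.

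Given a matching $\sigma$ on $L$ and $j\in\mathbb Z_3^L$, form a matching $\sigma^j$ as follows. Its *inner* pairs join $(a,*)$ to $(a,j_a)$, for every $a$. Its *cross* pairs join $(b,j_b+e)$ to $(c,j_c+e)$, for $bc\in\sigma$ and $e=1,2$. Give $(\sigma,j)$ the weight $\lambda(\sigma)$, and take the image under $(\sigma,j)\mapsto\sigma^j$. The total weight is $3^{|L|}=1$ in $\mathbb F_2$.

The points $(a,*)$ are never missed. Suppose that the matchings containing $y$ and missing $(a,i)$ have non-zero weight. Then $y$ consists of inner and cross pairs. Let $y'$ be the set of pairs of $L$ underlying its cross pairs. The weight is the product of two factors:

- the $\lambda$-weight of the matchings that contain $y'$ and miss $a$;
- the number of $j$ that satisfy $j_a\ne i$ and the conditions imposed by the pairs of $y$.

As the first factor is non-zero, $y'$ is a matching that misses $a$, and $|y'|\ge t-1$. The second factor splits over the pairs of $y'$ and the remaining points, and it is odd. So $y$ has an inner pair at $a$, since otherwise $j_a$ has exactly two choices. Likewise, $y$ has at least two pairs within the points replacing $b$ and $c$, for each $bc\in y'$, since a single cross pair leaves exactly two choices for $(j_b,j_c)$. Thus $|y|\ge2(t-1)+1=2t-1$. □

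*Proof of Theorem 5.2.* Let $t$ be the power of 2 with $k<t\le2k$. Put $R=\mathbb Z_{2t}$ and $N=t^2+2k$. The base graph $\Gamma=(V,E)$ has $2N$ disjoint paths on $N$ vertices, called *lines*, of which $N$ are *rows* and $N$ are *columns*. In addition, the $j$-th vertex of row $i$ is joined to the $i$-th vertex of column $j$.

Orient the edges arbitrarily. For $g\in R^E$, let $\partial g(v)$ be the net outflow at $v$. Let $E(U)$ be the set of edges incident with $U\subseteq V$.

For $b\in R^V$, the graph $\mathbf G_b$ has as vertices the pairs $(v,x)$, where $x\in R^{E(v)}$ has net outflow $b(v)$ at $v$. Vertices $(v,x)$ and $(v',x')$ are adjacent if $vv'$ is an edge on which $x$ and $x'$ agree. Fix $b$ with $\sum_vb(v)=t$, and put $\mathbf G=\mathbf G_0$ and $\mathbf H=\mathbf G_b$.

At most $4t^2\le16k^2$ vertices lie over each $v$, so the graphs have $O(k^6)$ vertices. For the expansions, take the preorder induced by any linear order of $V$. The strategy below respects it.

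To see that $\mathbf G\not\cong\mathbf H$, count homomorphisms from $\Gamma$, as in [22]. Each projects to an endomorphism of $\Gamma$. The lifts of a given endomorphism to $\mathbf H$ are the solutions of a linear system over $R$, and its lifts to $\mathbf G$ are the solutions of the homogeneous system. So $\mathbf G$ has at least as many lifts of each. The identity lifts to $\mathbf G$ but not to $\mathbf H$, because $\sum_v\partial g(v)=0\ne t$ for every $g$.

*Shifts.* For $U\subseteq V$ with $|U|\le2k$, call a line *$U$-free* if it avoids $U$. A *$U$-shift* is an element $g\in R^E$ whose *defect* $b-\partial g$ is supported on $U$-free lines. It gives an isomorphism $(v,x)\mapsto(v,x+g|_{E(v)})$ between the parts of $\mathbf G$ and $\mathbf H$ over $U$. The $U$-free lines induce a connected subgraph of $\Gamma$, which has the following consequence.

> $(*)$ Without changing a $U$-shift on $E(U)$, we can change its defect to any function that has sum $t$ and is supported on $U$-free lines.

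Duplicator keeps the pebbles related by a $U_0$-shift $g_0$, where $U_0$ is the set of base vertices under them. Suppose Spoiler names $p$ and takes up $2m$ pairs, so that now $|U_0|\le k-2m$. Let $Z$ be the group of all $z\in R^E$ that vanish on $E(U_0)$ and have $\partial z=0$. It acts by translation on both graphs.

For $|U|\le4m$, let $Y_U$ consist of the restrictions to $E(U)$ of the $(U_0\cup U)$-shifts that agree with $g_0$ on $E(U_0)$. By $(*)$, $Y_U$ is non-empty and is a single $Z$-orbit. Restriction maps $Y_{U'}$ onto $Y_U$ when $U\subseteq U'$.

**Claim 6.** *There are elements $\mu_U\in\mathbb F_p[Y_U]$, for $|U|\le2m$, that are compatible with restriction and such that $\mu_U$ generates the $\mathbb F_p[Z]$-module $\mathbb F_p[Y_U]$.*

*Proof of claim.* Let $p$ be odd. As $Z$ is an abelian 2-group, $\mathbb F_p[Z]$ is a product of fields $\varepsilon\mathbb F_p[Z]$. Each $\varepsilon\mathbb F_p[Y_U]$ has dimension at most one over its field, and the restriction maps are surjective.

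For each $\varepsilon$, fix if possible a set $U_\varepsilon$ of size at most $2m$ and a non-zero element of $\varepsilon\mathbb F_p[Y_{U_\varepsilon}]$. Lift this element uniquely to $\varepsilon\mathbb F_p[Y_{U\cup U_\varepsilon}]$, and restrict it to $U$. The results are compatible, and they are non-zero whenever $\varepsilon\mathbb F_p[Y_U]$ is. Let $\mu_U$ be their sum over $\varepsilon$.

Now let $p=2$. The ring $\mathbb F_2[Z]$ is local, so every weighting of $Y_U$ is a generator. Identify $L^+$ from Lemma 5.3 with a set of $U_0$-free rows, and $L^-$ with a set of $U_0$-free columns. By $(*)$, we may assume that the defect of $g_0$ is $\pm1$ at the first vertex of each line in $L^\pm$, and zero elsewhere.

For a matching $\sigma$, obtain $g_\sigma$ by adding to $g_0$ one unit of flow for each pair in $\sigma$. This flow runs from the first vertex of the row to the first vertex of the column, along the two lines and the edge joining them. Then $g_\sigma$ agrees with $g_0$ on $E(U_0)$, and its defect lies on the lines of $L$ missed by $\sigma$. Let $\mu_U$ be the image of $\lambda$ under $\sigma\mapsto g_\sigma|_{E(U)}$. These weightings are compatible.

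The restriction $g_\sigma|_{E(U)}$ is determined by the partners, if any, of the at most $2m$ lines of $L$ that meet $U$. Consider an event that specifies all these data and declares one of the lines missed. Expand every further condition "missed" as 1 minus the sum over possible partners. This expresses the event through events of the kind in Lemma 5.3, with $|y|\le2m-1<t-1$. Its weight is therefore zero.

In all remaining events, $g_\sigma$ is a $(U_0\cup U)$-shift. So $\mu_U$ is supported on $Y_U$. ◁

*Duplicator's reply.* She partitions the $2m$-tuples of each graph into $Z$-orbits. If an orbit $P$ lies over the set $U$, all $y\in Y_U$ translate it to the same orbit, which she takes as $f(P)$. This defines a bijection $f$. Any tuple of $P$ and any tuple of $f(P)$ are related by an element of $Y_U$, so her invariant holds after the round.

For an $m$-tuple $\vec u$ lying over the set $U$, define her matrix on the basis vector $e_{\vec u}$ by
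$$\Theta e_{\vec u}=\sum_{y\in Y_U}\mu_U(y)\,e_{\vec u+y}.$$
This matrix has one diagonal block for each tuple in $V^m$. Since $\mu_U$ is a generator, composing a block with a suitable element of $\mathbb F_p[Z]$ gives a single translation. Hence $\Theta$ is invertible.

Finally, let an orbit $P$ lie over $U$. For each $y\in Y_U$, the translation matrix $T_y$ on tuples over $U$ satisfies $T_y\chi_P=\chi_{f(P)}T_y$. Sum these equations with coefficients $\mu_U(y)$. By compatibility, the result is $\Theta\chi_P=\chi_{f(P)}\Theta$. The reply is thus legal, and Duplicator can play forever. □

## 6 Discussion

The number of pebbles needed for graphs on $n$ vertices is now confined between two powers of $n$, with exponents $1/6$ and $6/7+o(1)$. For colour classes of size $d$, the corresponding exponents are $1/2$ and $3$. We have no reason to think that any of the four is optimal.

Dawar and Holm [10] asked whether each invertible-map equivalence is refined by some level of their matrix-equivalence game, which characterises finite-variable rank logic. On $d$-bounded structures, with the primes up to $d$, the answer is positive, because both games decide isomorphism at a fixed level. For rank logic, fix a complete sketch of one structure and unroll the deletion process in the proof of Theorem 3.5. This gives a sentence whose number of variables and arity depend only on $d$ and the vocabulary. For arbitrary structures we leave the question open.

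Theorem 3.2 also bears on constraint satisfaction. The partial solutions that survive cohomological $k$-consistency [20] have integer designs through them, and these can be reduced modulo any prime. So for $k\ge3rd^2$ that algorithm solves every system of $r$-ary coset constraints over a subgroup of $\mathrm{Sym}(d)$. Lichter and Pago [18] asked whether some tractable template defeats it, and we now know that no coset template does. It would be interesting to extend the argument from cosets to all relations preserved by a Mal'tsev operation.
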